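\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\del{\partial}
\newcommand\wt{\widetilde}
\newcommand\eps{\varepsilon}
\newcommand\II{\mathrm{II}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cH{\mathcal{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}

\title{Positive Ricci curvature on the boundaries of handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n\ge 10$, let $W^{n+1}$ be a simply connected manifold built from handles of index at most $n/2-2$. Then $\del W$ admits a Ricci positive metric. Nothing is assumed about the attaching maps or the tangent bundle. If handles up to the middle dimension are allowed, as in a Stein domain, then $\del W\times S^5$ admits such a metric. The proof realises arbitrary vector bundles as tangent bundles of blow-ups along immersed submanifolds.
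\end{abstract}

\maketitle

\section{Introduction}

We construct Ricci positive metrics by combining a flexible form of the Bakry--\'Emery condition with a splitting theorem from stable homotopy theory. The theorems are stated in Section \ref{subsec:results}. Section \ref{subsec:background} describes the earlier work on which they build.

Manifolds are smooth and, unless they are open subsets or strata, compact. Simply connected spaces are connected. The second fundamental form $\II$ of a boundary is taken with respect to the outward unit normal $\nu$, so that a Euclidean ball has $\II>0$.

\subsection{Main results}\label{subsec:results}

A closed simply connected manifold of dimension at least five admits positive scalar curvature unless it is spin with non-zero $\alpha$-invariant \cite{GL,St}. No further obstruction to positive Ricci curvature is known for these manifolds. Examples are nevertheless hard to find, because there is no general surgery theorem for Ricci curvature.

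The natural place to look for such a theorem is among the boundaries of handlebodies. By a \emph{handlebody of index at most $d$} we mean a manifold with a handle decomposition in which every index is at most $d$. Crowley and Wraith \cite{CW} proved that attaching $2k$-handles to $D^{4k}$, $k\ge 2$, always produces a boundary which admits positive Ricci curvature. Their handlebodies have the homotopy type of a wedge of spheres. We treat handlebodies with arbitrary simply connected homotopy type and arbitrary tangent bundle.

\medskip
\noindent{\bf Theorem A.} {\it Let $n\ge 10$ and let $W^{n+1}$ be a simply connected handlebody of index at most $n/2-2$. Then $\del W$ admits a metric of positive Ricci curvature.}
\medskip

Thus a simply connected $n$-manifold admits positive Ricci curvature whenever it is obtained from $S^n$ by surgeries on spheres of dimension at most $n/2-3$. The spheres and their framings are arbitrary, and each sphere may run over the earlier surgeries in any way.

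We reach the middle dimension after multiplying by a sphere whose dimension does not depend on $n$.

\medskip
\noindent{\bf Theorem B.} {\it Let $M^n$, $n\ge 5$, be a closed simply connected manifold which bounds a handlebody of index at most $(n+1)/2$. Then $M\times S^k$ admits a metric of positive Ricci curvature for all $k\ge 5$.}
\medskip

A Stein domain has no handles above the middle dimension. So Theorem B applies to every simply connected Stein fillable manifold of dimension at least five. This includes the simply connected links of smoothable isolated complex singularities in those dimensions.

As in \cite[Theorem A$'$]{CW} and \cite{BCS}, the existence of the handlebody can be expressed by bordism. Factor the stable normal bundle of $M$ as $M\to B_M\to BO$, where $B_M$ is the normal $(\lfloor n/2\rfloor-1)$-type of $M$ in the sense of Kreck \cite{Kr}. The first map is $\lfloor n/2\rfloor$-connected, and it defines a class $[M]$ in the bordism group $\Omega_n(B_M)$ of normal $B_M$-manifolds.

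\medskip
\noindent{\bf Theorem B$'$.} {\it Let $M^n$, $n\ge5$, be closed and simply connected, with $[M]=0\in\Omega_n(B_M)$. Then $M\times S^k$ admits a metric of positive Ricci curvature for $k\ge 5$ if $n$ is odd, and for $k\ge 6$ if $n$ is even.}
\medskip

These results fall short of a full surgery theorem. We do not remove the sphere factor in the middle dimension. We also do not remove the homotopy sphere from the main theorem of \cite{CW}.

All three theorems follow from a statement about the handlebodies themselves. For a metric $g$, a function $f$ and a number $q>0$, the Bakry--\'Emery tensor is
\[ \Ric^q_f=\Ric+\Hess f-\tfrac1q\,df\otimes df. \]
Its positivity becomes a stronger condition as $q$ decreases.

\medskip
\noindent{\bf Theorem C.} {\it Let $d\ge 3$ and let $V$ be a simply connected handlebody of index at most $d$ and dimension at least $2d+2$. Then for every $q>0$ there is a pair $(g,f)$ on $V$ with $\Ric^q_f>0$ and $\II>0$.}
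\medskip

Every finite simply connected $d$-complex, together with any stable vector bundle, is the homotopy type and tangent bundle of such a $V$. In this generality the dimension $2d+2$ is within two of the best possible; see Remark \ref{rem:limit}.

The strategy is as follows. Call a manifold \emph{admissible} if it satisfies the conclusion of Theorem C. If $V$ is admissible then $\del(V\times D^3)$ admits positive Ricci curvature (Proposition \ref{prop:close}). Admissibility survives the removal of handles of index at least three (Proposition \ref{prop:remove}). By general position it therefore holds for parallelisable handlebodies, which embed in a round sphere.

The main difficulty is the tangent bundle. For each bundle over a $d$-complex we need an admissible manifold of dimension about $2d$ whose tangent bundle induces it. We obtain this manifold by blowing up an \emph{immersed} submanifold of codimension four, an operation which preserves admissibility (Theorem \ref{thm:modify}). Each sheet changes the tangent bundle by a difference of plane bundles, and where sheets cross these changes add. A variant of the Segal--Becker splitting shows that every oriented stable bundle arises in this way, at first in a manifold of very large dimension (Proposition \ref{prop:high}). Surgery on the multiple point strata then brings the dimension down to $2d+1$ (Theorem \ref{thm:universal}).

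The geometric part of the argument also has the following consequence.

\medskip
\noindent{\bf Theorem D.} {\it Let $B'$ be obtained from a closed Ricci positive manifold by finitely many blow-ups along closed submanifolds with complex normal bundles. Then $B'\times S^2$ admits a metric of positive Ricci curvature.}
\medskip

Section \ref{sec:admissible} recasts admissibility as a pointwise inequality with a free vector field. Section \ref{sec:modify} uses that field to blow up submanifolds and to remove handles. Section \ref{sec:tangent}, which is purely topological, constructs the blow-ups with prescribed tangent bundle. The main theorems are deduced in Section \ref{sec:proofs}.

\subsection{Geometric background}\label{subsec:background}

The Ricci positive surgery theorems of Sha and Yang \cite{SY} and Wraith \cite{Wr2} require the surgery sphere to be round and very small compared with its normal discs. This holds for the fibres of a sphere bundle, which is why these theorems apply to plumbings along trees \cite{Wr1,CW}. Following Perelman \cite{Pe}, Burdick \cite{Bu} introduced core metrics in order to form connected sums, and Reiser \cite{Re} extended the plumbing theorem to bases with core metrics. These methods do not give a way to perform surgery on a general sphere which passes through earlier handles.

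Lott \cite{Lo} showed that if a closed manifold $B$ has $\Ric^k_f>0$ with $k\ge2$, then $B\times S^k$ has a Ricci positive warped product metric. Hupp, Naber and Wang \cite{HNW} used a warped $S^2$-factor to blow up points of a four-manifold while keeping a lower Ricci bound. Reiser and Tripaldi \cite{RT} proved that $\Ric^q_f>0$ is preserved, for each $q$, under connected sum with a manifold which has a core metric. These two results are the closest predecessors of Theorem \ref{thm:modify}, and they contain the case of Theorem D in which the centres are points. The paper \cite{RT} also proves a theorem on higher surgeries for $q=\infty$, and Li \cite{Li} has obtained $\Ric^\infty_f>0$ on all exotic spheres of dimension at least seven. Those results give Ricci positive metrics after multiplication by a sphere of unspecified dimension.

Several of our tools are borrowed. Converting a spectral Ricci bound into a Bakry--\'Emery bound by a conformal change is a known device; see \cite{Stu,CMT}, and \cite{BT} for manifolds with boundary. The logarithmic cut-off in Lemma \ref{lem:germ} is the one used in Gromov's local flexibility lemma \cite{BH}. Proposition \ref{prop:circle} is a weighted form of the circle bundle theorem of \cite{BB,GPT}. Lemma \ref{lem:split} is a variant of theorems of Segal \cite{Se} and Becker \cite{Be}. It is analogous to Deligne's induction theorem for orthogonal representations \cite{De}.

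\section{Admissible manifolds}\label{sec:admissible}

In Section \ref{subsec:relaxed} we give a working definition of admissibility and show that it agrees with the one in the Introduction. In Section \ref{subsec:bundles} we pass from an admissible manifold to circle bundles over it, and to closed Ricci positive manifolds.

\subsection{A relaxed curvature condition}\label{subsec:relaxed}

Fix $q,\Lambda>0$. For a metric $g$, a function $f$ and a vector field $w$ on $V$, write $\dv_f w=\dv w-df(w)$ and $\Delta_f=\dv_f\nabla$. Put
\[ E(w)=\dv_fw-\Lambda|w|^2,\qquad \cR=\Ric^q_f+E(w)\,g,\qquad \cS=\II-\langle w,\nu\rangle\, g|_{\del V}. \]

\begin{Definition}
The triple $(g,f,w)$ is a \emph{$(q,\Lambda)$-structure} if $\cR>0$ on $V$ and $\cS>0$ on $\del V$. The manifold $V$ is \emph{admissible} if it has a $(q,\Lambda)$-structure for all $q,\Lambda>0$.
\end{Definition}

The inequalities are invariant under the rescaling $(g,f,w)\mapsto(\lambda^2g,f,\lambda^{-2}w)$.

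\begin{Lemma}\label{lem:quasi}
Let $V$ be connected. Suppose that $\II\ge0$, that $\Ric^q_f\ge0$, and that $\Ric^q_f$ is positive definite at some point. Then $V$ has a $(q,\Lambda)$-structure for every $\Lambda$.
\end{Lemma}

\begin{proof}
Choose a closed ball on which $\Ric^q_f>0$. Solve $\Delta_fu=a$, $\del_\nu u=-1$, where $a$ is positive outside the interior of this ball. The one integral condition for solvability is met by choosing $a$ suitably inside the ball. Take $w=\eps\nabla u$ with $\eps$ small.
\end{proof}

\begin{Proposition}\label{prop:conformal}
A connected manifold $V^m$ is admissible if and only if for every $q>0$ it carries a pair $(g,f)$ with $\Ric_f^q>0$ and $\II>0$.
\end{Proposition}

\begin{proof}
Given such a pair, take $w=0$. Conversely, let $(g,f,w)$ be a $(q,\Lambda)$-structure. Integration by parts gives
\[ \int_V\bigl(\Lambda^{-1}|\nabla u|^2-E(w)u^2\bigr)e^{-f}+\int_{\del V}\langle w,\nu\rangle u^2e^{-f}=\Lambda^{-1}\int_V|\nabla u+\Lambda uw|^2e^{-f}\ge0. \]
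So the first eigenfunction $u>0$ of this quadratic form satisfies
\[ -\Lambda^{-1}\Delta_fu\ge E(w)u,\qquad \Lambda^{-1}\del_\nu u=-\langle w,\nu\rangle u. \]
For $h=\Lambda^{-1}\log u$ this reads $-\Delta_fh\ge E(w)+\Lambda|dh|^2$ and $\del_\nu h=-\langle w,\nu\rangle$.

Set $\hat g=e^{2h}g$ and $\hat f=f+(m-2)h$. The conformal change formulae give $\II(\hat g)=e^h\cS>0$ and
\[ \Ric(\hat g)+\Hess_{\hat g}\hat f=\Ric+\Hess f-(\Delta_fh)g-2\,df\,dh-(m-2)\,dh^2, \]
where products of $1$-forms are symmetric. There is a constant $C=C(m,q)$ such that
\[ \tfrac1qa^2-2ab-(m-2)b^2-\tfrac1{2q}\bigl(a+(m-2)b\bigr)^2\ge-Cb^2 \]
for all real $a,b$, because the coefficient of $a^2$ is positive. Hence
\[ \Ric^{2q}_{\hat f}(\hat g)\ge\cR+(\Lambda-C)|dh|^2g. \]
This is positive if $\Lambda\ge C$, and $q$ was arbitrary.
\end{proof}

\begin{Lemma}\label{lem:corner}
Suppose that $\del V$ consists of two faces meeting transversally in a corner, that $\cR>0$, and that $\cS>0$ on each face. Then the corner can be rounded so as to give a $(q,\Lambda)$-structure.
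\end{Lemma}

\begin{proof}
Near the corner write $V=\{t_1\le0,\ t_2\le0\}$, and put $\Hess^wt=\Hess t-dt(w)g$. The condition $\cS>0$ on $\{t_i=0\}$ says that $\Hess^wt_i>0$ on $\ker dt_i$. After replacing $t_i$ by $e^{Ct_i}-1$ with $C$ large, both forms $\Hess^wt_i$ are positive definite near the corner. Let $t=\mu(t_1,t_2)$ be a regularised maximum. Since $\mu$ is convex, with non-negative partial derivatives of sum one, we have $dt\ne0$ and $\Hess^wt>0$ near the corner. Restrict the structure to $\{t\le0\}$.
\end{proof}

\subsection{Adding fibres}\label{subsec:bundles}

\begin{Proposition}\label{prop:circle}
Let $V$ be connected and admissible, and let $Q\to V$ be a principal circle bundle whose Euler class is not torsion. Then $Q$ is admissible.
\end{Proposition}

\begin{proof}
Take $(g,f)$ with $\Ric^q_f>0$ and $\II>0$. By weighted Hodge theory with absolute boundary conditions, there is a connection $\theta$ whose curvature $F$ satisfies $d^*(e^{-f}F)=0$ and $\iota_\nu F=0$. Give $Q$ the metric $g+\eps^2\theta^2$, and pull back $f$.

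For the unit vertical field $U$ and a horizontal vector $Y$ we have
\[ \Ric^q_f(U,U)=\tfrac{\eps^2}4\textstyle\sum_{i,j}F_{ij}^2,\qquad \Ric^q_f(U,Y)=\tfrac\eps2e^fd^*(e^{-f}F)(Y)=0. \]
On horizontal vectors, $\Ric^q_f$ differs from the tensor on $V$ by $O(\eps^2)$. The second fundamental form of $\del Q$ is the pull-back of that of $\del V$, since its mixed term is a multiple of $\iota_\nu F$. As $F$ is not identically zero, Lemma \ref{lem:quasi} applies for small $\eps$.
\end{proof}

We recall Perelman's gluing theorem (\cite[Section 4]{Pe}, \cite[Theorem 2]{BWW}). Suppose that two Ricci positive manifolds have isometric boundaries and that the sum of their second fundamental forms is positive definite. Then their union admits a Ricci positive metric.

\begin{Proposition}\label{prop:close}
If $V$ is connected and admissible, then $\del(V\times D^3)$ admits a metric of positive Ricci curvature.
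\end{Proposition}

\begin{proof}
Take $(g,f)$ with $\Ric^2_f>0$ and $\II>0$, and put $\varphi=e^{-f/2}$. The metric $g+\eps^2\varphi^2ds_2^2$ on $V\times S^2$ has Ricci tensor $\Ric_f^2$ along $V$. Along $S^2$ its Ricci curvature is $(\eps\varphi)^{-2}+O(1)$, and there are no mixed terms. So it is Ricci positive for small $\eps$, as in \cite{Lo}. With $Y=\del V$, the second fundamental form of $Y\times S^2$ is $\II$ along $Y$ and $\del_\nu\varphi/\varphi$ times the metric along $S^2$.

It remains to fill in $Y\times D^3$. Let $D$ be a geodesic ball in a round $3$-sphere, smaller than a hemisphere, whose boundary is the unit $2$-sphere. Choose a function $p$ on $D$ with $p|_{\del D}=0$ and $\Delta p<0$. Scale $p$ so that $|\del_\nu p|/\varphi$ is everywhere smaller than the principal curvatures of $Y$. On $Y\times D$ put
\[ G_0=g|_Y+\eps^2\varphi^2g_D,\qquad u=\log(1+\eps p),\qquad G=e^{2u}G_0. \]

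We measure tensors with $G_0$. Then $|du|=O(1)$ and $\Delta_{G_0}u=\Delta p/(\eps\varphi^2)+O(1)$. The Hessian of $u$ is zero along $Y$, is $O(1)$ on mixed pairs, and is $O(\eps^{-1})$ along $D$. By the conformal change formula, $\Ric(G)$ is
\[ -\frac{\Delta p}{\eps\varphi^2}+O(1)\ \text{ along }Y,\qquad \frac{\Ric_D}{\eps^2\varphi^2}+O(\eps^{-1})\ \text{ along }D, \]
and $O(1)$ on mixed pairs. It is therefore positive for small $\eps$.

The boundary of $(Y\times D,G)$ is isometric to that of $V\times S^2$. Its principal curvatures are $\del_\nu p/\varphi$ along $Y$, and are positive of order $\eps^{-1}$ along $S^2$. Perelman's theorem now applies.
\end{proof}

\section{Modifications along immersed submanifolds}\label{sec:modify}

In this section we show that admissibility is preserved by blowing up an immersed submanifold, and by deleting a neighbourhood of an embedded one. The mechanism is Hardy's inequality. In codimension $c\ge3$ the field $w=a\,\del_r/r$ has $E(w)=a(c-2-\Lambda a)/r^2$, which is positive for small $a$. This absorbs the curvature created by any change of metric which is slow in the variable $\log r$.

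\subsection{Centres and models}\label{subsec:centres}

Let $c\ge3$ and let $H\subset O(c)$ be a closed subgroup. An \emph{$H$-centre} in $V$ consists of the following data:
\begin{itemize}
\item a neat immersion $Z\to V$ of codimension $c$, such that it and its restriction $\del Z\to\del V$ are self-transverse;
\item a reduction of its normal bundle to $H$;
\item a tubular neighbourhood, that is, an extension to an immersion of the normal disc bundle which takes the part over $\del Z$ into $\del V$.
\end{itemize}
The preimages of a point of $V$ in the disc bundle are the \emph{sheets} at that point. Their number is bounded. Each sheet gives a locally defined tautological section $\sigma_i$ of an $H$-vector bundle, and we put $r_i=|\sigma_i|$.

We use two $H$-equivariant maps $\pi\colon X\to\R^c$, which we call \emph{models}.
\begin{enumerate}
\item[(i)] $\R^c=\C^k$ with $k\ge2$, $X$ is the blow-up at the origin, and $H$ lies in the group generated by $U(k)$ and complex conjugation.
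\item[(ii)] $X=\{|x|\ge1/2\}$ and $\pi$ is the inclusion. Here we require the centre to be embedded.
\end{enumerate}
For small $\lambda>0$, let $V^X$ be the manifold given locally by
\[ \{(x,p_1,\dots,p_r):\ \sigma_i(x)=\lambda\pi(p_i)\text{ for each sheet }i\}. \]
In case (i) this is the \emph{blow-up} of $V$ along the centre, also written $\wt V$. In case (ii) it is the complement of a tubular neighbourhood of $Z$, and we round its corner.

\begin{Theorem}\label{thm:modify}
If $V$ has a $(q,\Lambda)$-structure, then so does $V^X$.
\end{Theorem}

We begin with the models themselves.

\begin{Lemma}\label{lem:model}
Each model has an $H$-invariant $(q,\Lambda)$-structure $(g_X,f_X,w_X)$ with $E(w_X)>0$ and the following property. Over $\{|x|\ge1\}$ the map $\pi$ is an isometry, $f_X=0$, and $w_X=a\,r^{-3/2}\del_r$, where $r=|x|$ and $0<a\le1/(4\Lambda)$.
\end{Lemma}

\begin{proof}
We first construct a rotationally symmetric pair $(g,f)$ with these properties:
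\begin{itemize}
\item $\Ric^q_f\ge0$, and $\II=0$ if there is a boundary;
\item the weighted volume of the orbits is non-decreasing in the radial arclength $r$;
\item outside a compact set, $f=0$ and $g$ is a cone $d\rho^2+b^2\rho^2ds^2_{c-1}$ with $0<b<1$.
\end{itemize}

In case (i) we follow \cite{Pe}. Write the round metric on $S^{2k-1}$ as $\theta^2+g_{FS}$ using the Hopf fibration, and put $l=2k-2$. The Ricci tensor of $dr^2+A^2\theta^2+B^2g_{FS}$ has eigenvalues
\begin{gather*}
-\frac{A''}A-l\frac{B''}B,\qquad -\frac{A''}A-l\frac{A'B'}{AB}+l\frac{A^2}{B^4},\\
-\frac{B''}B-\frac{A'B'}{AB}-(l-1)\frac{B'^2}{B^2}+\frac{l+2}{B^2}-2\frac{A^2}{B^4}.
\end{gather*}
For small $\eps$ let $B$ be even, with $B(0)=\eps$, $B''(0)>0$, $0\le B''\le\eps/(2l)$, and $B''=0$ for $r\ge\eps/2$. Its final slope $b$ is less than $\eps^2$. Let $A=\sin r$ until this meets $B$, and $A=B$ afterwards, with the corner smoothed concavely.

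For $r\le\eps/2$ the first two eigenvalues are at least $1/2$, and the third is at least $l/B^2-O(1)$. For $r\ge\eps/2$ we have $A''\le0=B''$, $0<A'\le1$ and $1/3\le A/B\le1$, so again all three are non-negative. Take $f=0$.

In case (ii) let $u$ be a concave non-decreasing function on $(1,\infty)$, equal to $\sqrt{r-1}$ near $1$ and constant for $r\ge2$. Put $f=-q\log(u/u(2))$. For small $\tau$ choose $h\ge1$ on $[1+\tau,\infty)$ with
\[ h'(1+\tau)=0,\qquad 0\le h''\le2/\tau,\qquad h=r\ \text{ for } r\ge1+2\tau. \]
For the metric $dr^2+b^2h^2ds_{c-1}^2$ we have
\[ \Ric^q_f(\del_r,\del_r)=-(c-1)h''/h-q\,u''/u. \]
This is non-negative for small $\tau$, because $-u''/u\ge1/(16\tau^2)$ wherever $h''\ne0$. The other eigenvalue is $(c-2)/(bh)^2$ plus a term independent of $b$. It is positive if $b$ is small.

In both cases we now choose $w=\omega\,\del_r$. Up to the start of the cone take $\omega=\eps'r$ with $\eps'$ small. There $E(w)\ge\omega'-\Lambda\omega^2>0$. On the cone continue $\omega>0$ so that
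\[ \rho\omega\le\frac1{4\Lambda},\qquad\rho\omega'\ge-\frac32\omega. \]
We arrange that $\rho\omega=1/(4\Lambda)$ on a long interval $J$, and that $\omega$ is eventually a multiple of $\rho^{-3/2}$.

Next we open the cone. Replace the warping function $b\rho$ by $\rho\,e^{-\phi(\log\rho)}$, where $\phi$ decreases from $\log(1/b)$ to $0$ while $\rho$ crosses $J$. If $J$ is long enough we can have $|\phi'|,|\phi''|\le\delta$ for any given $\delta\in(0,1)$. Then $\Ric\ge-3c\delta/\rho^2$ on $J$, and the metric is Euclidean beyond $J$. From the start of the cone onwards the orbits have mean curvature at least $(c-1)/\rho$, so
\[ E(w)\ge\frac\omega\rho\Bigl(c-1-\frac32-\frac14\Bigr)\ge\frac{\omega}{4\rho}. \]
On $J$ the right side is $1/(16\Lambda\rho^2)$. Hence $\cR>0$ everywhere if $\delta$ is small. Finally rescale, and identify the result with $X$ by a change of radial coordinate.
\end{proof}

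\subsection{Changing the metric near a centre}

Fix an $H$-connection $D$ on the normal bundle of the centre. After shrinking the tube and rescaling the $\sigma_i$, we may assume that the tube has radius $1$, and that at each point the components of all the $D\sigma_i$ are linearly independent. We may assume the same for their restrictions to $\del V$.

Call a metric $g_1$ \emph{adapted} if these components are orthonormal and, along $\del V$, orthogonal to the conormal. These conditions are affine in the dual metric and can be met near each point. So adapted metrics exist, by a partition of unity. Fix one.

Let $N_i$ be the span of the vectors dual to the components of $D\sigma_i$. The spaces $N_i$ are mutually orthogonal and are tangent to $\del V$ along $\del V$. Also $D\sigma_j(N_i)=0$ for $j\ne i$. The unit field $e_i=\nabla r_i$ lies in $N_i$ and satisfies
\begin{equation}\label{eq:div}
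\dv_{g_1}e_i=\frac{c-1}{r_i}+O(1).
\end{equation}
A partition of unity also gives a vector field $\xi$ which points strictly inwards along $\del V$ and has $D\sigma_i(\xi)=0$ for every sheet.

\begin{Lemma}\label{lem:germ}
If $V$ has a $(q,\Lambda)$-structure, then it has one with $(g,f)=(g_1,0)$ near the image of $Z$.
\end{Lemma}

\begin{proof}
Let $(g_0,f_0,w_0)$ be the given structure. For small $\delta>0$ there are $\tau\in(0,\delta)$ and a cut-off function $\chi_0$, equal to $1$ on $[0,\tau]$ and $0$ on $[\delta,\infty)$, with $|\chi_0'|\le\delta/r$ and $|\chi_0''|\le\delta/r^2$. Indeed, a slowly varying function of $\log r$ will do. Put
\[ \chi=1-\prod_i\bigl(1-\chi_0(r_i)\bigr),\qquad g=(1-\chi)g_0+\chi g_1,\qquad f=(1-\chi)f_0. \]
Fix a cut-off $\vartheta$ which equals $1$ on $[0,1/2]$ and vanishes near $1$. Define
\[ s_i=\sqrt{r_i^2+\tau^2},\qquad S=\sum_i\frac{\vartheta(r_i)}{s_i^2},\qquad v=\sum_i\vartheta(r_i)\Bigl(\frac{r_ie_i}{s_i^2}+\frac{\xi}{s_i}\Bigr). \]
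Below, $C$ denotes constants independent of $\delta$ and $\tau$.

Wherever some $r_i<\tau$, the function $\chi$ is locally constant. Elsewhere $r_i\ge s_i/\sqrt2$ for all $i$. Hence $|d\chi|\le C\delta\sqrt S$ and $|\nabla d\chi|\le C\delta S$. The triple $(g,f,w_0)$ therefore satisfies
\begin{equation}\label{eq:error}
\cR\ge-C-C\delta S,\qquad\cS\ge-C-C\delta\sqrt S.
\end{equation}

We have $|v|\le C\sqrt S$. By \eqref{eq:div}, and since $c\ge3$ and $\xi(r_i)=0$,
\[ \dv_{g_1}v\ge S-C\sqrt S-C. \]
The logarithm of the density of $e^{-f}\mathrm{vol}_g$ with respect to $\mathrm{vol}_{g_1}$ has gradient at most $C+C\delta\sqrt S$. So for all small $\beta$ and $\delta$, computing with $(g,f)$,
\[ E(w_0+\beta v)-E(w_0)\ge\beta(S/2-C). \]
On $\del V$ we have $\langle v,\nu\rangle\le0$. On the part of $\del V$ in the support of $\chi$ we have $-\langle v,\nu\rangle\ge\sqrt S/C$.

Fix $\beta$ so small that $\beta C$ is less than the least eigenvalue of $\cR(g_0,f_0,w_0)$. Then $(g,f,w_0+\beta v)$ satisfies both inequalities off the support of $\chi$. On that support $S\ge1/(2\delta^2)$, so for small $\delta$ the gains from $\beta v$ exceed the losses \eqref{eq:error}.
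\end{proof}

\subsection{Inserting the model}

\begin{proof}[Proof of Theorem \ref{thm:modify}]
By Lemma \ref{lem:germ} we may start from a structure $(g,f,w_0)$ with $(g,f)=(g_1,0)$ wherever some $r_i\le r_*$, for some $r_*>0$. We shall let $\lambda\to0$, and constants are independent of $\lambda$.

Call a sheet at a point of $V^X$ \emph{inner} if $r_i\le2\lambda$, and \emph{outer} otherwise. Let $I$ be the set of inner sheets, and let $\cH$ be the orthogonal complement of $\bigoplus_{i\in I}N_i$. The connection splits the tangent space of $V^X$ as $\cH\oplus\bigoplus_{i\in I}T_{p_i}X$. Define
\[ g_\lambda=g|_{\cH}+\lambda^2\sum_{i\in I}g_X,\qquad f_\lambda=f+\sum_if_X(p_i). \]
These are smooth, since the model is Euclidean and unweighted where $r_i\ge\lambda$.

Let $\kappa=\prod_i\kappa_0(r_i/\lambda)$, where $\kappa_0$ is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $\vartheta$ now equal $1$ on $[0,r_*/2]$ and vanish near and beyond $r_*$. Let $\psi$ be a positive invariant function on $X$ which equals $r^{-3/2}$ outside the unit ball. For a small constant $\beta>0$ put
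\[ w_\lambda=\kappa w_0+\sum_iv_i,\qquad v_i=\vartheta(r_i)\bigl(\lambda^{-2}w_X(p_i)+\beta\lambda^{-1}\psi(p_i)\,\xi\bigr). \]
The fields $w_X(p_i)$ are orthogonal to each other and to $\xi$. Hence
\begin{equation}\label{eq:square}
|w_\lambda|^2\le|\kappa w_0|^2+\sum_i\Bigl(C|v_i|+\vartheta(r_i)^2\lambda^{-2}\bigl(|w_X|_{g_X}^2+C\beta^2\psi^2\bigr)(p_i)\Bigr).
\end{equation}
So we may estimate the contribution of each sheet to $E(w_\lambda)$ separately.

\emph{Outer sheets.} For such a sheet
\[ v_i=\vartheta(r_i)\lambda^{1/2}r_i^{-3/2}(ae_i+\beta\xi). \]
This field lies in $\cH$. Off the exceptional set, the measures $e^{-f_\lambda}\mathrm{vol}_{g_\lambda}$ and $\mathrm{vol}_{g_1}$ differ by a product of invariant functions of the $p_j$, $j\in I$, and these are constant along $\cH$. So the divergence of $v_i$ may be computed with $g_1$.

Use \eqref{eq:div}, \eqref{eq:square}, $r_i\ge\lambda$ and $\Lambda a\le1/4$. If $\beta$ is small and $r_i\le r_*/2$, the contribution of the sheet is at least
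\[ \lambda^{1/2}r_i^{-5/2}\bigl(a/8-Cr_i\bigr). \]
This is positive for $r_i$ below a fixed constant. For larger $r_i$ the contribution is $O(\lambda^{1/2})$. In every case it is at least $-C\lambda^{1/2}$. Also $\langle v_i,\nu\rangle\le0$ along $\del V$. Hence for small $\lambda$ both inequalities hold at all points with no inner sheet.

\emph{Inner sheets.} Consider a point with $I\ne\emptyset$. Its image in $V$ is within $O(\lambda)$ of a point $x_0$ at which $\sigma_i=0$ for all $i\in I$. If the image lies on $\del V$, take $x_0\in\del V$. Trivialise the $H$-bundles near $x_0$. Complete the $\sigma_i$, $i\in I$, to coordinates $(\sigma_i,y)$ centred at $x_0$, such that at $x_0$ the differential $dy$ vanishes on these $N_i$ and is an isometry on $\cH$. If $x_0\in\del V$, one component of $y$ can be taken to define $\del V$.

With $y=\lambda z$, we use $(p_i,z)$ as coordinates on $V^X$. In these coordinates the connection forms are $O(\lambda)$, and
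\[ \lambda^{-2}g_\lambda=\sum_{i\in I}g_X+|dz|^2+O(\lambda) \]
in $C^2$ on bounded sets, uniformly in $x_0$. Up to $O(\lambda)$ in $C^1$, the field $\lambda^2v_i$ is $w_X(p_i)+\beta\psi(p_i)\xi_0$, where $\xi_0$ is a constant vector in the $z$-directions.

Consider the product of these copies of $X$ with Euclidean space, with weight $\sum f_X(p_i)$ and field $\sum w_X(p_i)$. It has $\cR>0$, because each factor has both $\cR>0$ and $E(w_X)>0$. This positivity is uniform, as the $p_i$ range over a compact set. The terms $\beta\psi(p_i)\xi_0$ have no divergence and lower $E$ by $O(\beta^2)$. Fix $\beta$ small enough for this estimate and for the one on outer sheets.

The field $\kappa w_0$ is bounded and has divergence $O(\lambda^{-1})$. Including the outer sheets, we obtain
\[ \cR\ge\bigl(C^{-1}\lambda^{-2}-C\lambda^{-1}\bigr)g_\lambda>0. \]

The face over $\del V$ is totally geodesic in the product, so it has $\II=O(1)$. On this face $-\langle w_\lambda,\nu\rangle\ge C^{-1}\lambda^{-1}-C$. Hence $\cS>0$ there.

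In case (ii) there is also the face $\{p\in\del X\}$. It too is totally geodesic in the product, and $w_X$ points strictly inwards along it. So $\cS>0$ on this face as well. Lemma \ref{lem:corner} completes the proof.
\end{proof}

\subsection{Removing handles}

We use the following theorem of Wall \cite[Theorem 3]{Wa2}. If a connected cobordism $C$ is $r$-connected relative to one end, and $r\le\dim C-4$, then it is built from that end with no handles of index at most $r$.

\begin{Proposition}\label{prop:remove}
Let $B$ be admissible and simply connected, of dimension at least six. Let $V$ be a submanifold of codimension zero in its interior. Suppose that $V$ and $\del V$ are simply connected and that $H_2(V)\to H_2(B)$ is onto. Then $V$ is admissible.
\end{Proposition}

\begin{proof}
The closure $C$ of $B\setminus V$ is simply connected by van Kampen's theorem. By excision, $H_i(C,\del V)=0$ for $i\le2$. So $B$ is obtained from $V$ by attaching handles of index at least three.

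The cocore of the last handle is an embedded centre of codimension at least three. Deleting a neighbourhood of it removes that handle. Apply Theorem \ref{thm:modify} with model (ii), and repeat.
\end{proof}

\section{The tangent bundles of blow-ups}\label{sec:tangent}

Let $O(2)$ act on $\C^2$ by $(s,t)\mapsto(e^{i\theta}s,t)$ and $(s,t)\mapsto(\bar s,\bar t)$. In this section a \emph{centre} is an $O(2)$-centre of codimension four for this action, and \emph{framed} means stably framed. Our goal is the following result.

\begin{Theorem}\label{thm:universal}
Let $K$ be a finite connected complex of dimension at most $d$, where $d\ge3$. Let $\eta$ be an oriented stable vector bundle over $K$, and let $m\ge2d$. Then there is a simply connected framed handlebody $U^{m+1}$ of index at most $d$, with a centre, such that:
\begin{enumerate}
\item the blow-up $\wt U$ is simply connected and $H_2(\wt U)$ is cyclic;
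\item some map $K\to\wt U$ pulls back the stable tangent bundle to $\eta$.
\end{enumerate}
\end{Theorem}

Sections \ref{subsec:split} and \ref{subsec:high} realise $\eta$ with no control on the dimension. Section \ref{subsec:reduce} reduces the dimension.

\subsection{A splitting lemma in $KO$-theory}\label{subsec:split}

The blow-up of $\C^2$ has an invariant chart $(s,u)$ with $t=su$. Let $\gamma$ be the universal bundle over $BO(2)$. As real representations, the $s$-plane and the $u$-plane both correspond to $\gamma$, while the $t$-plane corresponds to $\gamma'=\det\gamma\oplus\R$.

Multiplication by $s$ maps the $u$-plane equivariantly to the $t$-plane, and is invertible for $s\ne0$. It therefore defines a class
\[ \tau\in\wt{KO}(MO(2)), \]
whose restriction to the zero section is $\gamma-\det\gamma-1$.

\begin{Lemma}\label{lem:split}
Let $K$ be a finite connected complex. Every oriented class $\eta\in KO(K)$ of rank zero is the pull-back of $\tau$ under a stable map $K_+\to MO(2)$.
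\end{Lemma}

\begin{proof}
For any finite complex $K$, let $I(K)\subset KO(K)$ be the set of such pull-backs. It is a module over the stable cohomotopy ring of $K$, and it is natural for stable maps. It contains $\zeta-\det\zeta-1$ for every plane bundle $\zeta$. Its elements vanish on the $1$-skeleton, since $MO(2)$ is simply connected. We show that $I(K)$ contains both $2\eta$ and an odd multiple of $\eta$.

Segal's theorem \cite{Se} says that every complex $K$-theory class of rank zero is the pull-back of $L-1$ under a stable map to some $\C P^N$, where $L$ is the Hopf bundle. The realification of $L-1$ lies in $I(\C P^N)$. Applying this to $\eta\otimes\C$ gives $2\eta\in I(K)$.

Call a bundle $\zeta$ \emph{good} if $\zeta\equiv\det\zeta+(\rk\zeta-1)$ modulo $I$. Plane bundles are good. A sum of two good bundles is good, as one sees by considering the plane bundle $\det\zeta_1\oplus\det\zeta_2$.

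Let $p$ be a double cover. The direct image $p_*$ is induced by the stable transfer map \cite{KP}, so it preserves $I$. For good $\zeta$ we thus have
\[ p_*\zeta\equiv p_*\det\zeta+(\rk\zeta-1)\,p_*1. \]
The right side is a sum of plane bundles. The two sides have the same determinant, since they agree on the $1$-skeleton. Hence $p_*\zeta$ is good.

Now write $\eta=E-2k$, where $E$ has rank $2k$. Let $P$ be a Sylow $2$-subgroup of the symmetric group $\Sigma_k$. Let $\pi\colon K'\to K$ be the bundle associated to $E$ with fibre $O(2k)/(O(2)\wr P)$. This fibre has odd Euler characteristic $\chi=[\Sigma_k:P]$, because $O(2)\wr\Sigma_k$ is the normaliser of a maximal torus.

Since $P$ is a $2$-group, $\pi^*E$ is a sum of direct images of plane bundles under towers of double covers. So it is good, and as it is oriented, $\pi^*\eta\in I(K')$. The Becker--Gottlieb transfer \cite{BG} now gives $(\chi+z)\eta\in I(K)$, where $z$ is a reduced stable cohomotopy class. As $z$ is nilpotent, $\chi^N\eta\in I(K)$ for large $N$.
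\end{proof}

\subsection{Realisation in high dimensions}\label{subsec:high}

We first recall the direct image under an immersion $e\colon T\to P$ of codimension zero, where $T$ is open and $P$ is closed. Let a compactly supported class on $T$ be given by a bundle map $\alpha\colon E\to F$ which is invertible off a compact set $C$. Choose a map $t\colon\R^a\to F$ from a trivial bundle, such that for each $x\in P$ the induced map to $\bigoplus_{y\in e^{-1}(x)\cap C}F_y$ is onto. The spaces
\begin{equation}\label{eq:index}
\bigl\{(v,(u_y)):\ t_y(v)=\alpha_y(u_y)\text{ for all }y\in e^{-1}(x)\bigr\}
\end{equation}
form a vector bundle over $P$. Its class minus $a$ is the \emph{direct image} of $[\alpha]$. This is the index bundle of the family $\bigoplus_y\alpha_y$.

The direct image agrees with the map induced by the stable Pontrjagin--Thom collapse, just as for finite covers. To see this, embed a neighbourhood of $C$ in $P\times\R^{8l}$ over $P$. The collapse produces the sum over the sheets of $\alpha_y$ times a Bott element centred at the corresponding point of $\R^{8l}$. Translating all these points to the origin gives the direct image times the Bott element.

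\begin{Proposition}\label{prop:high}
Let $\eta$ be an oriented stable bundle over a finite connected complex $K$. There is a closed framed manifold $P$ with a centre, and a map $K\to\wt P$ which pulls back the stable tangent bundle to $\eta$.
\end{Proposition}

\begin{proof}
The double $P_0$ of a Euclidean regular neighbourhood of $K$ is closed and framed, and has $K$ as a homotopy retract. So we may assume $K=P_0$.

Represent $\eta$ by a stable map as in Lemma \ref{lem:split}. Transversality gives a closed submanifold $Y\subset P_0\times\R^L$ with normal bundle $\gamma\oplus\R^L$. By the compression theorem \cite{RS}, an isotopy makes the summand $\R^L$ vertical. Then $Y\to P_0$ is an immersion with normal bundle $\gamma$, and we make it self-transverse (compare \cite{KS}). Thus $\eta$ is the direct image of $\tau$ from a tubular neighbourhood of $Y$. Write $s_i$ for the tautological sections on its sheets.

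Choose $t\colon\R^a\to\gamma'$ as above, surjective on all the sheets simultaneously. Extend it to $\R^{a+1}=\R^a\oplus\R v_0$ by $t(v_0)=0$. Put
\[ P=P_0\times S^a,\qquad Z=\{(y,v)\in Y\times S^a:\ t_y(v)=0\}. \]
Then $Z\to P$ is a centre, with sections $\sigma_i=(s_i,t_i(v))$.

The submanifold $P_0\times\{v_0\}$ lifts to $\wt P$ by setting $u_i=0$ on every sheet. Near this lift, $\wt P$ is given by the equations $t_i(v)=s_iu_i$. So the normal bundle of the lift is exactly the bundle \eqref{eq:index} for $\tau$, which is stably $\eta$. Since $P_0$ is framed, the proposition follows.
\end{proof}

\subsection{Reducing the dimension}\label{subsec:reduce}

For a manifold $N$ with a centre, let $N_r$ be the set of points with exactly $r$ preimages in $Z$. It is a submanifold of codimension $4r$, diffeomorphic to the interior of a compact manifold. Its normal bundle has structure group $H_r=O(2)\wr\Sigma_r$, and is classified by a map
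\[ \nu_r\colon N_r\to BH_r. \]
Here $BH_0$ is a point. We take centres to be products on a collar of the boundary.

\begin{Lemma}\label{lem:surgery}
Let $U^{m+1}$ be a framed manifold with a centre. Let $e_0,\dots,e_R\ge0$ be integers with $2e_r\le m-4r$. Then we can attach handles of index at most $\max e_r$ to $U$, extending the framing and the centre, so that on the new boundary each $\nu_r$, $r\le R$, is $e_r$-connected. The manifold $Z$ changes by handles of index at most $\max_{r\ge1}e_r$.
\end{Lemma}

\begin{proof}
Write $N=\del U$, and argue by descending induction on $r$. The framing identifies the stable normal bundle of $N_r$ with the pull-back under $\nu_r$ of the universal $\R^{4r}$-bundle. So $\nu_r$ is a normal map. The space $BH_r$ has finite skeleta, and $\dim N_r\ge2e_r$.

By surgery below the middle dimension \cite[Theorem 1.2]{Wa3}, finitely many normal surgeries on spheres $S^i\subset N_r$, with $-1\le i<e_r$, make $\nu_r$ an $e_r$-connected map. The case $i=-1$ adds a disjoint sphere.

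Each such surgery comes with a trivialisation of the $H_r$-bundle over $S^i$. Using $\sigma_1,\dots,\sigma_r$ as normal coordinates, we extend the framed sphere in $N_r$ to an embedding
\[ S^i\times D^{m-i}\subset N,\qquad D^{m-i}\subset\R^{m-4r-i}\times(\R^4)^r, \]
on which the $\sigma_j$ are the projections to the factors $\R^4$. Attach $D^{i+1}\times D^{m-i}$ to $U$ along this embedding, and extend the $\sigma_j$ by the same formulae. The framing extends because the surgery is normal. The effect on $N_r$ is the given surgery, and the strata $N_{r'}$ with $r'>r$ are untouched.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Apply Lemma \ref{lem:surgery} to the empty manifold, with
\[ e_r=d-2r\qquad(0\le r\le d/2). \]
This is allowed since $2e_r=2d-4r\le m-4r$. We obtain a framed handlebody $U^{m+1}$ of index at most $d$. Let $N=\del U$.

(1) The open stratum $N_0$ is $2$-connected, since $d\ge3$. Its complement has codimension four in $N$, so $N$ is $2$-connected. The pair $(U,N)$ is $(m-d)$-connected, so $U$ is $2$-connected too, and hence so is $U_0$. The complements of $N_0$ in $\wt N$ and of $U_0$ in $\wt U$ have codimension two. Therefore $\wt N$ and $\wt U$ are simply connected.

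Since $e_1\ge1$, the stratum $N_1$ is connected, and hence so is $\del Z$. The manifold $Z$ has handles of index at most $d-2<\dim Z$, so it has no closed component. Thus $Z$ is connected, and so is $U_1$. By the Thom isomorphism, $H_2(\wt U,U_0)$ is cyclic. As $H_2(U_0)=0$, the group $H_2(\wt U)$ is cyclic.

(2) Let $P$ be given by Proposition \ref{prop:high}. Choose $a,a'>d$ so that
\[ (N\times D^{a+1})\sqcup(P\times D^{a'+1}) \]
is a manifold of a single, large dimension. Give it the product centre, and apply Lemma \ref{lem:surgery} with $e_r=d+1$ for $0\le r\le d/2$. The surgery spheres have dimension at most $d$. By general position within each stratum, they can be chosen to miss fixed copies $N\times\{\mathrm{pt}\}$ and $P\times\{\mathrm{pt}\}$ in the boundary.

The new boundary $N'$ thus contains $N$ and $P$, and its centre is a product near each of them. So $\wt N'$ contains $\wt N$ and $\wt P$ with trivial normal bundles. As in (1), $\wt N'$ is simply connected. We claim that
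\begin{equation}\label{eq:conn}
H_i(\wt N',\wt N)=0\qquad\text{for }i\le d.
\end{equation}

For $r\le d/2$ the map $N_r\to BH_r$ is $(d-2r)$-connected, and $N'_r\to BH_r$ is $(d+1)$-connected. So $N_r\to N'_r$ is $(d-2r)$-connected. Let $\wt N_r$ and $\wt N'_r$ be the preimages of these strata in the blow-ups. They are bundles with fibre $(\C P^1)^r$, so $\wt N_r\to\wt N'_r$ is also $(d-2r)$-connected.

Let $\wt N'_{\le r}$ be the open set $\bigcup_{j\le r}\wt N'_j$, and define $\wt N_{\le r}$ similarly. Then $\wt N'_r$ is a submanifold of codimension $2r$, closed in $\wt N'_{\le r}$, and $\wt N$ meets it transversally in $\wt N_r$. The Thom isomorphism, with coefficients twisted by the normal orientation character, gives
\[ H_i\bigl(\wt N'_{\le r},\ \wt N'_{\le r-1}\cup\wt N_{\le r}\bigr)\cong H_{i-2r}\bigl(\wt N'_r,\wt N_r\bigr). \]
For $i\le d$ the right side vanishes. If $r\le d/2$ this is the connectivity just proved, and if $r>d/2$ the degree is negative. Induction on $r$ gives \eqref{eq:conn}.

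By the relative Hurewicz theorem, $(\wt N',\wt N)$ is $d$-connected. So the composite $K\to\wt P\subset\wt N'$ deforms into $\wt N=\del\wt U$. The stable tangent bundles of $\wt P$ and $\wt N$ are both restrictions of that of $\wt N'$. Hence the resulting map $K\to\wt U$ pulls back the stable tangent bundle to $\eta$.
\end{proof}

\section{Handlebodies and their boundaries}\label{sec:proofs}

We now combine the two halves of the paper, using the classification of thickenings in the stable range \cite[Section 5]{Wa1}.

Let $K$ be a finite simply connected complex of dimension at most $d$, with $d\ge3$. Let $\eta$ be a stable bundle over $K$, and let $m\ge2d+1$. There is an $m$-dimensional handlebody $V$ of index at most $d$, with a homotopy equivalence $K\to V$ which pulls back the stable tangent bundle to $\eta$. It is unique up to diffeomorphism, and its boundary is simply connected. We call it the \emph{$m$-thickening} of $(K,\eta)$.

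Suppose that a map $K\to B^m$ pulls back the stable tangent bundle to $\eta$. By general position, the $m$-thickening then embeds in the interior of $B$ as a regular neighbourhood, in the given homotopy class.

\begin{proof}[Proof of Theorem C]
Write $\dim V=m+2$, so that $m\ge2d$. Then $V$ is the $(m+2)$-thickening of a pair $(K,\eta)$. Let $U^{m+1}$ be given by Theorem \ref{thm:universal}.

Since $U$ is framed, it embeds in the round sphere $S^{m+1}$. It is admissible by Proposition \ref{prop:remove}. By Theorem \ref{thm:modify}, so is $\wt U$.

Extend the map $K\to\wt U$ to $K\vee S^2$ by sending $S^2$ to a generator of $\pi_2(\wt U)\cong H_2(\wt U)$. Let $V_1\subset\wt U$ be the resulting $(m+1)$-thickening of $K\vee S^2$. By Proposition \ref{prop:remove}, $V_1$ is admissible.

It remains to dispose of the extra sphere. Let $Q\to V_1$ be the circle bundle whose Euler class vanishes on $K$ and generates $H^2(S^2)$. It is admissible by Proposition \ref{prop:circle}. The inclusion of $K$ lifts to $Q$, and the lift pulls back the stable tangent bundle to $\eta$. By the homotopy sequence of the bundle, $Q$ is simply connected and the lift is an isomorphism on $\pi_2$.

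Since $\dim Q=m+2$, the handlebody $V$ embeds in $Q$. It is admissible by Proposition \ref{prop:remove}. Proposition \ref{prop:conformal} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $d=\lfloor n/2\rfloor-2\ge3$. Then $W$ is the $(n+1)$-thickening of a pair $(K,\eta)$ with $\dim K\le d$. Let $V$ be the $(n-2)$-thickening of the same pair. By uniqueness, $W\cong V\times D^3$. Since $n-2\ge2d+2$, Theorem C and Proposition \ref{prop:close} apply.
\end{proof}

Theorems B and B$'$ follow from a single statement.

\begin{Theorem}\label{thm:product}
Let $M^n$ be closed and simply connected, and suppose that it bounds a handlebody $W$ of index at most $d$, where $3\le d\le n-2$. Then $M\times S^k$ admits a metric of positive Ricci curvature for all $k\ge\max\{5,\ 2d-n+4\}$.
\end{Theorem}

\begin{proof}
The pair $(W,M)$ is $(n-d)$-connected. So $W$ is simply connected and $H_2(M)\to H_2(W)$ is onto. The handlebody $W\times D^{k-3}$ has dimension $n+k-2\ge2d+2$, and is admissible by Theorem C.

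A collar of $M$ in $W$ gives an embedding of $M\times D^{k-2}$ in the interior of $W\times D^{k-3}$. The boundary $M\times S^{k-3}$ is simply connected because $k\ge5$. So $M\times D^{k-2}$ is admissible, by Proposition \ref{prop:remove}. Proposition \ref{prop:close} now gives a Ricci positive metric on $\del(M\times D^{k-2}\times D^3)=M\times S^k$.
\end{proof}

\begin{proof}[Proof of Theorems B and B$'$]
Theorem B is the case $d=\lfloor(n+1)/2\rfloor$ of Theorem \ref{thm:product}.

For Theorem B$'$, let $W$ be a null-bordism of $M$ over $B_M$. By surgery in its interior we may assume that $W\to B_M$ is $\lfloor(n+1)/2\rfloor$-connected. Then $(W,M)$ is $r$-connected for $r=\lfloor(n-1)/2\rfloor$, and $r\le\dim W-4$. By \cite[Theorem 3]{Wa2}, $W$ is built from $M$ with handles of index greater than $r$.

Dually, $W$ is a handlebody of index at most $d=n-r$, and $3\le d\le n-2$. The number $2d-n+4$ equals $5$ for odd $n$ and $6$ for even $n$. Apply Theorem \ref{thm:product}.
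\end{proof}

\begin{proof}[Proof of Theorem D]
A closed Ricci positive manifold is admissible. Blowing up in complex codimension one changes nothing, and in higher codimension it preserves admissibility by Theorem \ref{thm:modify}. Apply Proposition \ref{prop:close}.
\end{proof}

\begin{Remark}\label{rem:limit}
The Wu class $v_d$ vanishes on every manifold of dimension less than $2d$, with or without boundary. For even $d$, the restriction of $T\C P^d$ to $\C P^{d/2}$ has $v_d\ne0$. So this bundle over a $d$-complex is not induced from the tangent bundle of any manifold of dimension less than $2d$.

In particular, a general handlebody $W^{n+1}$ of index at most $d$ does not have the form $V\times D^3$ once $d>n/2-1$. The bound in Theorem A is thus within one of the limit of this method. Removing the sphere factor from Theorem B will require a different way of closing up the manifold.
\end{Remark}

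\end{document}
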